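\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\aden}{a_{\mathrm{den}}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Low degree points on generic complete intersections}
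\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the points of low degree on a generic complete intersection $X$ of dimension $n$ and large multidegree $(d_1,\ldots,d_c)$, over any finitely generated field of characteristic zero containing its coefficients. With finitely many exceptions, a closed point whose degree is at most a fixed multiple of $\deg X$ is cut out by a $c$-dimensional variety, up to a cycle of bounded degree. In particular, the least degree in which $X$ has infinitely many points, or a Zariski dense set of points, equals $d_1\cdots d_c$ up to an error bounded in terms of $n$ and $c$. We also determine, up to a bounded error, the least degree of an infinite set of points on a generic complete intersection in an arbitrary projective variety.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-introduction}

The \emph{degree} of a closed point $z$ on a projective variety $X$ over a field $L$ is the degree $[L(z):L]$ of its residue field. We consider the invariants
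\begin{align*}
a(X)&=\min\{e \mid X \text{ has infinitely many closed points of degree } e\},\\
\aden(X)&=\min\{e \mid \text{the closed points of degree } e \text{ are Zariski dense in } X\}.
\end{align*}
For a curve, both equal the arithmetic degree of irrationality of \cite{SV}. In general $a(X)\leq \aden(X)$, and $\aden(X)$ is the minimum of the density degree set of \cite{VV}.

For curves over number fields, these invariants are governed by Faltings' theorem on subvarieties of abelian varieties. Frey \cite{Frey} showed that $a(X)$ lies between half the gonality and the gonality. Debarre and Klassen \cite{DK} proved that a smooth plane curve of degree $d\geq 8$ has finitely many points of degree at most $d-2$, and that all but finitely many points of degree $d-1$ are cut out by lines through a rational point. Smith and Vogt \cite{SV} proved that $a(X)$ equals the gonality for smooth complete intersection curves of type $9\leq d_1<d_2\leq\cdots\leq d_c$. By a theorem of Lazarsfeld, this gives $a(X)\geq (d_1-1)d_2\cdots d_c$.

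In higher dimension the geometric side has been studied extensively. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU} computed the degree of irrationality of very general hypersurfaces of large degree, and asked for bounds for complete intersections that are multiplicative in the degrees. Chen, Church and Zhao \cite{CCZ} proved that the covering gonality of a general complete intersection of large multidegree is at least $(1-\varepsilon)d_1\cdots d_c$.

Much less is known on the arithmetic side (see \cite{CM} for open questions). A smooth complete intersection of dimension at least two has trivial Albanese variety, so the method used for curves is unavailable. Over function fields, Mourougane \cite{Mourougane} proved that rational points are not dense on general, sufficiently moving hypersurfaces of large degree. Huang, Kadets and Martin \cite{HKM} described the low degree points of the universal hypersurface over the function field of its parameter space.

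We treat generic complete intersections of every dimension and codimension, over every finitely generated extension of their field of coefficients. Let $L$ be a finitely generated extension of a field $k_0$ of characteristic zero. We call $X\subseteq\PP^{n+c}_L$ a \emph{generic complete intersection of type $(d_1,\ldots,d_c)$} if it is defined by forms of these degrees whose coefficients are algebraically independent over $k_0$. Taking $k_0=\QQ$, this covers a very general complex complete intersection over any finitely generated field containing its coefficients.

\begin{theorem}\label{thm-main}
For positive integers $n,c,m$, there are constants $d_0$ and $\kappa$ with the following property. Let $X\subseteq\PP^{n+c}_L$ be a generic complete intersection of type $(d_1,\ldots,d_c)$ with all $d_i\geq d_0$, and let $D=d_1\cdots d_c$.
\begin{enumerate}
\item All but finitely many closed points $z\in X$ of degree at most $mD$ satisfy an equality of zero-cycles
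$$z=X\cdot V-w,$$
where $V\subseteq\PP^{n+c}_L$ is a $c$-dimensional subvariety of degree at most $m$ meeting $X$ in a finite set, and $w$ is effective of degree at most $\kappa$.
\item The closed points of degree at most $mD$ represent finitely many classes in $\CH_0(X)$.
\item We have $D-\kappa\leq a(X)\leq \aden(X)\leq D$.
\end{enumerate}
\end{theorem}

The constants do not depend on $L$, although the finite exceptional set does. For $m=1$, part (1) says that almost all points of degree at most $\deg X$ lie on linear spaces of complementary dimension, as in the theorem of Debarre and Klassen. A curve of gonality $e$ has infinitely many points of degree at most $e$ over some finitely generated field, so part (3) also contains the bound of \cite{CCZ} for very general complete intersections.

In other ambient varieties, the answer is governed by their $c$-dimensional subvarieties.

\begin{theorem}\label{thm-ambient}
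The constants in Theorem \ref{thm-main} can be chosen so that the following also holds. Let $Y\subseteq\PP^{n+c}_L$ be a subvariety of dimension greater than $c$ and degree at most $m$. Let $\alpha$ be the least integer such that $Y$ contains infinitely many $c$-dimensional subvarieties of degree $\alpha$ defined over $L$. Then
$$\alpha D-\kappa\leq a(X\cap Y)\leq \alpha D.$$
\end{theorem}

\subsection{Organization} In \S\ref{sec-setup}, we attach to each closed point a trace that lies in a fixed finite-dimensional vector space. The three tools of the proof are developed in \S\ref{sec-tech}. In \S\ref{sec-main}, we combine them in an induction on the codimension and deduce both theorems.

\section{Setup}\label{sec-setup}

A variety over a field is an integral scheme of finite type, not necessarily geometrically integral, and a curve is a variety of dimension one. Let $X$ be a generic complete intersection defined by forms $F_1,\ldots,F_c$ of degrees $d_1\leq\cdots\leq d_c$. We write
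$$N=n+c,\qquad \sigma=d_1+\cdots+d_c,\qquad D=d_1\cdots d_c,\qquad r=\sigma-N-1-n,$$
and we assume $r\geq1$ when $c\geq 1$. The variety $X$ is smooth and geometrically integral, and it remains generic over every finitely generated extension of $L$. The Hilbert function of a subscheme $W\subseteq\PP^N$ is denoted by $h_W$.

\begin{definition}
A finite reduced subscheme $z\subseteq\PP^N$ is \emph{independent in degree $j$} if $h_z(j)=\deg z$, and \emph{dependent in degree $j$} otherwise.
\end{definition}

Independence is unaffected by field extensions, and it passes to subschemes and to higher degrees. The \emph{generic hyperplane section} of a variety $W\subseteq\PP^N_L$ is its intersection with $\sum t_ix_i=0$ over the field $L(t_0,\ldots,t_N)$. If $\dim W\geq1$, it is a variety of the same degree as $W$. In particular, the generic hyperplane section of a curve is a closed point.

Let $P$ be the product of the $c$ projective spaces parametrizing hypersurfaces of degrees $d_1,\ldots,d_c$, and let $\rho=\dim P$. The forms $F_i$ embed $k_0(P)$ in $L$. Adjoin to $k_0$ a transcendence basis of $L$ over $k_0(P)$, and let $k\subseteq\Lbar$ be the algebraic closure of the resulting field. Then $kL$ is a finite extension of $k(P)$. \emph{For the rest of this section we replace $L$ by $kL$ and work over $k$.} Let $S_j$ be the space of forms of degree $j$ over $k$, and let $B\rightarrow P$ be a smooth projective model of $L$.

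The universal complete intersection $\xX\subseteq\PP^N\times P$ is a fiber product of projective bundles over $\PP^N$, so it is smooth of dimension $\rho+n$. Twists refer to the hyperplane class of $\PP^N$. By adjunction, $K_\xX=\OO(\sigma-N-1)\otimes A^{-1}$ for a line bundle $A$ pulled back from $P$. The following global generation statement goes back to Clemens, Ein and Voisin.

\begin{lemma}[cf.\ \cite{Clemens, Ein, Voisin}]\label{lem-gg}
The bundle $\Omega^\rho_\xX(-r)\otimes A$ is globally generated.
\end{lemma}

\begin{proof}
This bundle is $\bigwedge^n(T_\xX(1))$, so it suffices to show that $T_\xX(1)$ is globally generated. The vector fields coming from the action of $GL_{N+1}$ generate the quotient of $T_\xX$ by the vertical tangent bundle $T_{\xX/\PP^N}$. Let $M_j$ be the kernel of $S_j\otimes\OO_{\PP^N}\rightarrow\OO_{\PP^N}(j)$. By the relative Euler sequences, $T_{\xX/\PP^N}$ is a quotient of a direct sum of the bundles $M_{d_i}$, each twisted by a globally generated line bundle on $P$. Multiplication gives a surjection $M_1\otimes S_{d_i-1}\rightarrow M_{d_i}$, and $M_1(1)=\Omega_{\PP^N}(2)$ is globally generated.
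\end{proof}

Let $U=H^0(\xX,\Omega^\rho_\xX(-r)\otimes A)$. Recall that the trace of a regular differential form along a generically finite surjection of smooth projective varieties is regular \cite{Mumford, Griffiths}. The same holds after twisting by a line bundle on the target. Given a closed point $z\in X$, choose a smooth projective model $Z$ of $L(z)$ with morphisms to $B$ and $\xX$, and define
$$\tau_z(u,G)=\Tr_{Z/B}\big((Gu)\vert_Z\big)\in H^0(B,K_B\otimes A)\qquad\text{for } u\in U,\ G\in S_r.$$
Whatever the degree and the height of $z$, the \emph{trace} $\tau_z$ lies in the finite-dimensional $k$-vector space
$$\tT=\Hom_k\big(U\otimes S_r,\,H^0(B,K_B\otimes A)\big).$$
We extend $\tau$ additively to zero-cycles.

Trivialize $K_B\otimes A$ at the generic point of $B$, and $\OO(1)$ at $z$. Then $u$ and $G$ have values $u(z),G(z)\in L(z)$, and
\begin{equation}\label{eqn-trace}
\tau_z(u,G)=\Tr_{L(z)/L}\big(u(z)G(z)\big).
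\end{equation}
Both sides extend $L$-linearly to $G\in S_r\otimes L$. Since $Z\rightarrow P$ is generically \'etale, the restriction map $\Omega^\rho_\xX\vert_Z\rightarrow K_Z$ is generically surjective. Hence Lemma \ref{lem-gg} gives
\begin{equation}\label{eqn-nonzero}
u(z)\neq0\quad\text{for some } u\in U.
\end{equation}

The trace is constant in algebraic families, in the following sense.

\begin{lemma}\label{lem-constant}
Let $T$ be a variety over $k$, let $W\subseteq T\times B$ be a dense open set, and let $\zZ\subseteq W\times_P\xX$ be a closed subscheme that is finite and \'etale over $W$. For general $t\in T(k)$, let $z_t\subseteq X$ be the fiber of $\zZ$ over the generic point of $\{t\}\times B$. Then $\tau_{z_t}$ is constant on a dense open subset of $T$.
\end{lemma}

\begin{proof}
We may assume that $T$ is smooth and projective and that $\zZ$ is irreducible. Choose a smooth projective compactification of $\zZ$ mapping to $T\times B$ and to $\xX$. Pulling back $Gu$ and taking the trace gives a global section of $\Omega^\rho_{T\times B}\otimes A$. For general $t$, its pullback to $\{t\}\times B$ is $\tau_{z_t}(u,G)$, as one sees over $W$. This pullback depends only on the component of the section in the direct summand $\mathrm{pr}_B^*(K_B\otimes A)$. As $T$ is projective, every global section of that summand comes from $B$.
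\end{proof}

\section{Proof techniques}\label{sec-tech}

We return to an arbitrary finitely generated field $L$. The points of low degree will be divided according to whether they are independent in degree $r-b$, where $b$ is a small multiple of $d_c$. An independent point can be recovered from its trace up to finitely many choices, and \S\ref{sec-recover} deduces that there are finitely many such points. A dependent point lies on a curve of controlled degree in the complete intersection defined by $F_1,\ldots,F_{c-1}$, by \S\ref{sec-curves}. The generic hyperplane section of this curve is again a dependent point, now in smaller codimension, and \S\ref{sec-lift} carries information about it back to the curve.

\subsection{Recovering a point from its trace}\label{sec-recover}

\begin{proposition}\label{prop-finite}
Let $0\leq b\leq r$. There are only finitely many closed points $z\in X$ such that
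\begin{enumerate}
\item $z$ is independent in degree $r-b$, and
\item the forms of degree $b$ vanishing at $z$ have finitely many common zeros on $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both conditions pass to the closed points of $z_{kL}$, so we may work in the setting of \S\ref{sec-setup}. Suppose that $z$ satisfies (1) and (2). By (1), the values $G'(z)$ for $G'\in S_{r-b}$ span $L(z)$ over $L$. Since the trace form is nondegenerate, (\ref{eqn-trace}) and (\ref{eqn-nonzero}) show that, for $G\in S_b\otimes L$,
\begin{equation}\label{eqn-kernel}
G(z)=0\iff \tau_z(u,GG')=0\ \text{ for all } u\in U \text{ and } G'\in S_{r-b}.
\end{equation}
By (2), the trace therefore determines $z$ up to finitely many possibilities.

Suppose that there are infinitely many such points. Their traces form an infinite subset of $\tT$. Let $T$ be a positive-dimensional component of its Zariski closure. On $T\times B$ there is a tautological map of vector bundles
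$$S_b\otimes\OO\longrightarrow (U\otimes S_{r-b})^\vee\otimes \mathrm{pr}_B^*(K_B\otimes A),$$
which has constant rank on a dense open set $W$. Its kernel is a family of linear systems, whose common zeros form a closed subset $\zZ\subseteq W\times_P\xX$. Give $\zZ$ the reduced structure. If $t=\tau_z$ and $\{t\}\times B$ meets $W$, then by (\ref{eqn-kernel}) the fiber of $\zZ$ over the generic point of $\{t\}\times B$ is finite and contains $z$. By semicontinuity of fiber dimension, we may shrink $W$ so that $\zZ\rightarrow W$ is finite and \'etale.

After a generically finite dominant base change $T'\rightarrow T$, every irreducible component $\zZ_i$ of $\zZ$ has geometrically irreducible generic fiber over $T'$. For general $t\in T'(k)$, the component $\zZ_i$ then determines a single closed point $z_{i,t}\in X$. By Lemma \ref{lem-constant}, its trace is an element $\tau_i\in\tT$ independent of $t$. For a dense set of $t\in T'(k)$, the image of $t$ in $\tT$ is $\tau_z$ for a point $z$ as above. This $z$ is one of the $z_{i,t}$, so the image of $t$ is one of the finitely many $\tau_i$. This contradicts $\dim T>0$.
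\end{proof}

The next statement is a version of the Cayley--Bacharach property used to bound gonality, as in \cite{BDELU}.

\begin{lemma}\label{lem-section}
The generic hyperplane section of any curve $C\subseteq X$ is dependent in degree $r$.
\end{lemma}

\begin{proof}
Again we extend scalars to $kL$, where $C$ may become reducible. For a general linear form $\ell\in S_1$, let $\Gamma_\ell$ be the corresponding section of $C$. By Lemma \ref{lem-constant}, $\tau=\tau_{\Gamma_\ell}$ does not depend on $\ell$. By (\ref{eqn-trace}), $\tau$ vanishes on $U\otimes \ell S_{r-1}$. General linear forms span $S_1$, so $\tau=0$.

If $\Gamma_\ell$ were independent in degree $r$, a form in $S_r\otimes L$ could take arbitrary values on it, and (\ref{eqn-trace}) and (\ref{eqn-nonzero}) would give $\tau\neq0$. So the sections by a Zariski dense set of hyperplanes are dependent. Independence is an open condition, and the lemma follows.
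\end{proof}

\subsection{Curves through dependent points}\label{sec-curves}

We use multiplier ideals in the manner of Angehrn and Siu \cite{AS}. Their method was applied to the separation of points on complete intersections in \cite{CCZ}. Here the points to be separated are Galois conjugate, which allows us to find a single curve through all of them.

We need the following result of Kawamata \cite[Proposition 1.5, Theorem 1.6]{Kawamata}. Let $\Delta$ be an effective $\QQ$-divisor on a smooth variety, and suppose that the pair is log canonical but not klt at a point $p$. Then one of the log canonical centers through $p$ is contained in all the others, and this minimal center is normal at $p$.

\begin{proposition}\label{prop-curve}
Let $Y\subseteq\PP^N_L$ be a smooth, geometrically integral projective variety of dimension $\nu\geq2$ with hyperplane class $H$, and let $z\in Y$ be a closed point. Suppose that the forms of degree $b$ vanishing at $z$ cut out a subset of $Y$ of dimension at most one. If $e>\nu b$ and $z$ does not impose independent conditions on $H^0(Y,K_Y+eH)$, then $z$ lies on a curve $C\subseteq Y$ defined over $L$ with
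$$\deg z\geq (e-\nu b)\deg C.$$
\end{proposition}

\begin{proof}
Let $\fa\subseteq\OO_Y$ be the ideal sheaf generated by these forms. Its log canonical threshold $\lambda$ is the same at all geometric points of $z$, and $\lambda\leq\nu$. Let $\Delta$ be $\lambda$ times the average of sufficiently many general members of the linear system, chosen over $L$. By \cite[Proposition 9.2.26]{PAG}, the pair $(Y,\Delta)$ is log canonical but not klt at the points of $z$, and it is klt outside the zero locus of $\fa$. Moreover $\Delta\equiv\lambda bH$. From now on we work over $\Lbar$.

We first observe that there cannot exist an ideal sheaf $\fb$ with zero set $z$, an integer $\ell>0$ and rational numbers $\gamma>0$ and $0<\eta<1$ such that
\begin{equation}\label{eqn-impossible}
\begin{gathered}
\fb(\ell)\text{ is globally generated},\qquad \gamma\ell<e-\nu b,\\
(Y,(1-\eta)\Delta,\fb^\gamma)\text{ is not klt at any point of } z.
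\end{gathered}
\end{equation}
Indeed, this pair is klt in a punctured neighborhood of $z$. The points of $z$ would thus be isolated zeros of its multiplier ideal $\mathcal J$. Nadel vanishing \cite[\S9.4]{PAG} gives $H^1(Y,\mathcal J\otimes\OO(K_Y+eH))=0$, so $z$ would impose independent conditions on $H^0(Y,K_Y+eH)$.

For $p\in z$, let $C_p$ be the minimal log canonical center of $(Y,\Delta)$ through $p$. The $C_p$ are Galois conjugate and have dimension at most one.

\textbf{Case 1:} Suppose that $C_p=\{p\}$. Take $\fb=\II_z$, choose $\ell$ such that $\fb(\ell)$ is globally generated, and choose $\gamma>0$ with $\gamma\ell<e-\nu b$. There is a divisor $E$ over $Y$ with center $p$ and log discrepancy zero for $(Y,\Delta)$. Its log discrepancy for the pair in (\ref{eqn-impossible}) is $\eta\ord_E\Delta-\gamma\ord_E\fb$, which is negative for small $\eta$. So this case does not occur.

\textbf{Case 2:} Suppose that $C_p$ is a curve. Then it is smooth at $p$, and it is the only log canonical center through $p$. Hence $C=\bigcup_p C_p$ is a curve over $L$ that is smooth along $z$. Its geometric components have the same degree and contain the same number of points of $z$.

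Assume for contradiction that $\deg z<(e-\nu b)\deg C$, and choose a rational number $\mu$ with $\deg z/\deg C<\mu<e-\nu b$. The $\QQ$-divisor $\mu H-z$ is ample on $C$. Let $q$ be large and divisible, let $\ell=q\mu$, and let $\fb\subseteq\OO_Y$ be the ideal of the divisor $qz\subseteq C$. Serre's theorems and the sequence
$$0\rightarrow\II_C(\ell)\rightarrow\fb(\ell)\rightarrow\OO_C(\ell H-qz)\rightarrow0$$
show that $\fb(\ell)$ is globally generated. Choose $\gamma$ with $1/q<\gamma<(e-\nu b)/\ell$. We will verify the last condition in (\ref{eqn-impossible}) for small $\eta$.

Fix $p\in z$. For smooth points $s\in C_p$, the ideals $\fb_s=\II_{C_p}+\fm_s^q$ form an algebraic family, and $\fb_p=\fb$ near $p$. On a log resolution of $(Y,\Delta)$, take a prime divisor $E$ with center $C_p$ whose log discrepancy $A_Y(E)$ over $Y$ equals $\ord_E\Delta$. Let $y$ be a function near $p$ that restricts to a local coordinate on $C_p$. For general $s$, the divisors $E$ and $\{y=y(s)\}$ meet transversally at a generic point of the fiber of $E$ over $s$, and no other exceptional divisor passes through this point. Let $v$ be the monomial valuation at this point with weights $q$ and $1$ on the two divisors. Its center on $Y$ is $s$, and
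$$A_Y(v)=qA_Y(E)+1,\qquad v(\Delta)\geq q\ord_E\Delta,\qquad v(\fb_s)\geq q.$$
The log discrepancy of $v$ for $(Y,(1-\eta)\Delta,\fb_s^\gamma)$ is therefore at most $1+\eta q\ord_E\Delta-\gamma q$. This is negative for small $\eta$, independently of $s$. So the pair is not klt at $s$ for general $s$. By the semicontinuity of log canonical thresholds \cite[\S9.5.D]{PAG}, the same holds for $s=p$. This gives (\ref{eqn-impossible}), a contradiction.
\end{proof}

To check the hypotheses on zero loci in Propositions \ref{prop-finite} and \ref{prop-curve}, we use a standard weak form of Macaulay's theorem.

\begin{lemma}\label{lem-macaulay}
For any subscheme $W\subseteq\PP^N$ and integers $1\leq b\leq s$, we have $h_W(b)\geq (b/s)^Nh_W(s)$.
\end{lemma}

\begin{proof}
Consider the monomials outside an initial ideal of $W$. Let each such monomial $x^I$ of degree $j+1$ give weight $I_i$ to $x^I/x_i$, for every $i$ with $I_i>0$. It gives a total weight of $j+1$, while a monomial of degree $j$ receives at most $j+N+1$. Hence $(j+1)h_W(j+1)\leq(j+N+1)h_W(j)$. It follows that $h_W(b)\geq h_W(s)\prod_{i=1}^N\frac{b+i}{s+i}$.
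\end{proof}

\subsection{Lifting from a hyperplane section}\label{sec-lift}

The following lemma is proved by differentiating with respect to the hyperplane, a classical approach to lifting problems (see \cite{CC}).

\begin{lemma}\label{lem-lift}
Let $C\subseteq\PP^N_L$ be a curve, and let $\Gamma$ be its generic hyperplane section over $L'=L(t_0,\ldots,t_N)$. Suppose that $\Gamma$ lies on a variety $V'\subseteq\PP^N_{L'}$ of dimension $c$ and degree $v$, and that every form of degree at most $v+1$ vanishing on $\Gamma$ vanishes on $V'$. Then $C$ lies on a variety $V\subseteq\PP^N_L$ of dimension $c+1$ and degree $v$.
\end{lemma}

\begin{proof}
We may assume that $x_0$ does not vanish identically on $C$. Let $p=(1:p_1:\cdots:p_N)$ and $q=(1:q_1:\cdots:q_N)$ be the generic points of $\Gamma$ and $V'$. Write $\partial_i=\partial/\partial t_i$, acting on forms through their coefficients.

We have $L'(p)=L(C)(t_1,\ldots,t_N)$, where $t_0=-\sum_{i\geq1}t_ip_i$. For $1\leq i\leq N$, differentiation by $t_i$ over $L(C)$ annihilates the coordinates of $p$ and restricts to $\partial_i-p_i\partial_0$ on $L'$. Let $G$ be a form of degree at most $v$ vanishing on $V'$. Differentiating $G(p)=0$, we see that $x_0\partial_iG-x_i\partial_0G$ vanishes on $\Gamma$, and hence on $V'$. That is,
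\begin{equation}\label{eqn-derivation}
(\partial_iG)(q)-q_i(\partial_0G)(q)=0.
\end{equation}

The cones over general linear projections of $V'$ to $\PP^{c+1}$ have degree $v$, and their equations generate the ideal of $V'$ at its generic point. So (\ref{eqn-derivation}) shows that the derivation $\partial_i-q_i\partial_0\colon L'\rightarrow L'(q)$ extends to a derivation of $L'(q)$ over $L(q)$. These $N$ derivations are linearly independent, so $L'(q)$ has transcendence degree at least $N$ over $L(q)$. It has transcendence degree $N+1+c$ over $L$. Hence the closure $V$ of the image of $q$ in $\PP^N_L$ has dimension at most $c+1$, and it contains $C$.

The form $\sum t_ix_i$ vanishes on $\Gamma$, and hence on $V'$. So $V'$ lies in the generic hyperplane section of $V$, which is a variety of dimension at most $c$. The two are therefore equal.
\end{proof}

The hypothesis on forms will come from B\'ezout's theorem.

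\begin{lemma}\label{lem-bezout}
Suppose that every curve in $X_{\Lbar}$ has degree at least $3D/4$. Let $V\subseteq\PP^N_L$ be a $c$-dimensional variety, and let $s\geq1$ satisfy $s\deg V<3d_1/4$. Then $X\cap V$ is finite. Moreover, if $z\in X\cap V$ is a closed point of degree at least $3D/4$, then every form of degree at most $s$ vanishing at $z$ vanishes on $V$.
\end{lemma}

\begin{proof}
Let $W\subseteq\PP^N_{\Lbar}$ be a variety. We claim that the components of $X\cap W$ of codimension $i$ in $W$ have total degree at most $\deg W$ times the largest product of the degrees of $i$ different forms $F_l$ not vanishing on $W$. For $i=0$ this is clear. For $i\geq1$ we may assume that some $F_l$ does not vanish on $W$, and we apply induction to the components of $W\cap\{F_l=0\}$, on which $F_l$ vanishes. For $i\leq c-1$, the bound is at most $(D/d_1)\deg W$.

A positive-dimensional component of $(X\cap V)_{\Lbar}$ would thus have degree less than $3D/4$, as would its linear curve sections. So $X\cap V$ is finite. If a form $G$ of degree at most $s$ does not vanish on $V$, apply the claim to the components of $V\cap\{G=0\}$, which have dimension $c-1$. They contain at most $(D/d_1)s\deg V<3D/4$ geometric points of $X$, so $G$ does not vanish at $z$.
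\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-ambient}}\label{sec-main}

\subsection{Induction on the codimension}

We treat points, curves and Hilbert functions together. In the next statement we allow $c=0$, in which case $X=\PP^N$, $D=1$ and $\sigma=0$. For $c=1$, results like part (1) appear in \cite{HKM, CY}.

\begin{proposition}\label{prop-induction}
Given integers $N>c\geq0$ and $m\geq1$ and a real number $0<\varepsilon\leq1/4$, there is a constant $d_0$, independent of $L$, such that the following hold for every generic complete intersection $X\subseteq\PP^N_L$ of codimension $c$ with all $d_i\geq d_0$.
\begin{enumerate}
\item Every curve $C\subseteq X$ of degree at most $mD$ lies on a $(c+1)$-dimensional variety $V\subseteq\PP^N_L$ with $\deg C\geq(1-\varepsilon)D\deg V$.
\item Every variety $W\subseteq X_{\Lbar}$ of dimension $j\geq1$ satisfies $h_W(\sigma+s)\geq\frac D2\binom{s+j}{j}$ for all $s\geq0$.
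\item If $c\geq1$, all but finitely many closed points $z\in X$ of degree at most $mD$ lie on a $c$-dimensional variety $V\subseteq\PP^N_L$ with $\deg z\geq(1-\varepsilon)D\deg V$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $c=0$, take $V=C$ in (1), and use a finite linear projection to $\PP^j$ for (2). Now let $c\geq1$. The forms $F_1,\ldots,F_{c-1}$ define a generic complete intersection $X'$ of dimension $n+1$ and degree $D/d_c$. By induction, we may assume that (1) and (2) hold for $X'$ with $2m$ and $\varepsilon/2$ in place of $m$ and $\varepsilon$. Put
$$\delta=\frac{\varepsilon}{4(N+1)},\qquad b=\lceil\delta d_c\rceil.$$
For $d_0$ large enough, we have $1\leq b\leq r$ and
\begin{equation}\label{eqn-large}
\Big(\frac{\delta}{N}\Big)^N\frac{d_c}{4}>m,\qquad n+(n+2)b\leq\frac{\varepsilon d_c}{2},\qquad 2m(2m+1)<\frac{3d_1}{4}.
\end{equation}
Each step below applies over every finitely generated extension of $L$.

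\textbf{Step 1:} \emph{If a closed point $z\in X$ of degree at most $mD$ is dependent in degree $r-b$, then it lies on a variety $V$ as in (3).}

Suppose that the forms of degree $b$ vanishing at $z$ all vanish on a surface $W\subseteq X'_{\Lbar}$. Then $h_W(b)\leq h_z(b)\leq mD$. On the other hand, (2) for $X'$ with $s=d_c$ gives $h_W(\sigma)\geq Dd_c/4$. Since $b/\sigma\geq\delta/N$, Lemma \ref{lem-macaulay} and (\ref{eqn-large}) give $h_W(b)>mD$, a contradiction. So these forms cut out a subset of $X'$ of dimension at most one.

The variety $X'$ is projectively normal, and $(r-b)H=K_{X'}+eH$ with $e=d_c-n-b$. By Proposition \ref{prop-curve} and (\ref{eqn-large}), $z$ lies on a curve $C\subseteq X'$ with
$$\deg z\geq\big(d_c-n-(n+2)b\big)\deg C\geq(1-\varepsilon/2)\,d_c\deg C.$$
In particular $\deg C\leq2mD/d_c$. By (1) for $X'$, the curve $C$ lies on a $c$-dimensional variety $V$ with $\deg C\geq(1-\varepsilon/2)(D/d_c)\deg V$. Hence $\deg z\geq(1-\varepsilon)D\deg V$.

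\textbf{Step 2:} \emph{Proof of (1).}

By Step 1, every closed point of degree less than $3D/4$ is independent in degree $r-b$. By Lemma \ref{lem-section}, the generic hyperplane section of a curve in $X$ is dependent in degree $r$, and hence in degree $r-b$. So every curve in $X_{\Lbar}$ has degree at least $3D/4$.

Let $C\subseteq X$ be a curve of degree at most $mD$. By Step 1, its generic hyperplane section $\Gamma$ lies on a $c$-dimensional variety $V'$ with $\deg C\geq(1-\varepsilon)D\deg V'$. In particular $\deg V'\leq2m$. By Lemma \ref{lem-bezout} and (\ref{eqn-large}), every form of degree at most $2m+1$ vanishing on $\Gamma$ vanishes on $V'$. Lemma \ref{lem-lift} now gives (1).

\textbf{Step 3:} \emph{Proof of (2).}

Enlarge $L$ so that $W$ is defined over it, and let $\Gamma$ be the section of $W$ by $j$ generic hyperplanes. By Step 2, $\Gamma$ has at least $3D/4$ geometric points. By the uniform position theorem \cite[Chapter III, \S1]{ACGH}, the Galois group acts on them as the full symmetric group. So any $\lceil D/2\rceil$ of them form a single closed point over a suitable finite extension. As $\lceil D/2\rceil<3D/4$, this point is independent in degree $r-b\leq\sigma$. Hence $h_\Gamma(\sigma+s)\geq D/2$ for all $s\geq0$. For a variety $W$ and a hyperplane $H$ not containing it, we have $h_W(i)-h_W(i-1)\geq h_{W\cap H}(i)$. Summing this inequality over $\sigma\leq i\leq\sigma+s$, once for each of the $j$ hyperplanes, gives (2).

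\textbf{Step 4:} \emph{Proof of (3).}

By (2), every curve $W\subseteq X_{\Lbar}$ has $h_W(\sigma+d_c)\geq Dd_c/2$. Since $\sigma+d_c\leq Nd_c$, Lemma \ref{lem-macaulay} and (\ref{eqn-large}) give $h_W(b)>mD$. So if $\deg z\leq mD$, the forms of degree $b$ vanishing at $z$ have finitely many common zeros on $X$. By Proposition \ref{prop-finite}, only finitely many such $z$ are independent in degree $r-b$. Step 1 applies to all the others.
\end{proof}

\subsection{Bounding the residual cycle}

Two dimension counts will improve the relative error $\varepsilon$ to an absolute one.

\begin{lemma}\label{lem-count}
There are constants $\kappa_1,\kappa_2$, depending only on $n,c,m$, such that the following hold when all $d_i$ are large in terms of $n,c,m$. Let $V,V'\subseteq\PP^N_{\Lbar}$ be reduced subschemes of pure dimension $c$ and degree at most $m$.
\begin{enumerate}
\item If $V$ and $V'$ have no common component, then $X\cap V\cap V'$ has at most $\kappa_1$ points.
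\item The scheme $X\cap V$ has length at most $\kappa_2$ at each of its points.
\end{enumerate}
\end{lemma}

\begin{proof}
Such subschemes form a bounded family, parametrized by a scheme of finite type over $\QQ$ of some dimension $M$. The tuples $F=(F_1,\ldots,F_c)$ violating (1) or (2) form a constructible set defined over $\QQ$. Since $X$ is generic, it suffices to show that this set is not dense.

For (1), a pair $(V,V')$ together with $s$ distinct points of $V\cap V'$ depends on at most $2M+(c-1)s$ parameters. If all $d_i\geq s-1$, containing the points imposes $cs$ independent conditions on $F$. Taking $s=2M+1$ shows that $\kappa_1=2M$ works.

For (2), let $j=M+c+1$ and $\kappa_2=m^nj^c$, and assume that all $d_i\geq j$. Fix $V$ and $x\in V$, and choose general affine coordinates $y_1,\ldots,y_N$ centered at $x$. On $V$, each of $y_{c+1},\ldots,y_N$ satisfies a monic equation of degree at most $m$ over the polynomial ring in $y_1,\ldots,y_c$. The affine coordinate ring of $V$ is thus generated by at most $m^n$ elements as a module over this ring. Hence, for every nonzero polynomial $g$ of degree at most $j$ with $g(0)=0$, the tuple $(g(y_1),\ldots,g(y_c))$ cuts out a subscheme of $V$ of length at most $\kappa_2$ at $x$. After homogenizing, these tuples and zero form a $j$-dimensional linear subspace of the space of all $F$.

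The tuples $F$ for which the length at $x$ exceeds $\kappa_2$, or is infinite, are those with $\dim\OO_{V,x}/((F)+\fm_x^{\kappa_2+1})>\kappa_2$. They form a closed cone that meets the above subspace only at the origin, so the cone has codimension at least $j$. The pairs $(V,x)$ depend on at most $M+c<j$ parameters, which proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Let $\varepsilon=1/(4m)$ and $\kappa=\kappa_1\kappa_2$. Choose $d_0>\max\{\kappa,2m^2\}$ so that Proposition \ref{prop-induction} and Lemma \ref{lem-count} apply.

By Proposition \ref{prop-induction}(3), all but finitely many closed points $z$ of degree at most $mD$ lie on a $c$-dimensional variety $V$ with $\deg z\geq(1-\varepsilon)D\deg V$. As $m/(1-\varepsilon)<m+1$, we have $\deg V\leq m$. The set $X\cap V$ is finite by Lemma \ref{lem-count}(2), so
$$w=X\cdot V-z$$
is an effective zero-cycle of degree at most $\varepsilon D\deg V\leq D/4$. Proposition \ref{prop-induction}(3) also shows that $X$ has finitely many closed points of degree less than $3D/4$. Hence only finitely many cycles $w$ occur. The class of $z$ in $\CH_0(X)$ is $(\deg V)H^n-[w]$, which proves (2).

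The cycles $w$ that occur for only one variety $V$ account for finitely many points $z$, which we discard. Suppose that $w$ occurs for two different varieties $V$ and $V'$. Being integral over $L$, they have no common geometric component. So $w$ is supported on at most $\kappa_1$ geometric points. The multiplicity of $X\cdot V$ at a point is at most the length of $X\cap V$ there, and hence at most $\kappa_2$. Therefore $\deg w\leq\kappa$, which proves (1).

Part (1) gives $a(X)\geq D-\kappa$. A general linear projection $X\rightarrow\PP^n_L$ is finite of degree $D$. The field $L$ is Hilbertian, since it is a finitely generated transcendental extension of $k_0$. So the fibers over a Zariski dense set of rational points are closed points of degree $D$. This gives $\aden(X)\leq D$ and proves (3). \qed

\subsection{Proof of Theorem \ref{thm-ambient}}

Linear sections of $Y$ show that $\alpha\leq m$. By Theorem \ref{thm-main} and its proof, all but finitely many closed points $z\in X\cap Y$ of degree less than $\alpha D-\kappa$ have degree at least $3D/4$ and satisfy $z=X\cdot V-w$ with $\deg w\leq\kappa$. For these points, $\deg V<\alpha$. The variety $Y$ is cut out set-theoretically by forms of degree at most $m$. Lemma \ref{lem-bezout} applies with $s=m$, by Proposition \ref{prop-induction}(1), and shows that $V\subseteq Y$. There are finitely many such $V$, and each meets $X$ in a finite set. Hence $a(X\cap Y)\geq\alpha D-\kappa$.

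Conversely, let $V\subseteq Y$ be a $c$-dimensional variety of degree $\alpha$. By Lemma \ref{lem-count}(2), the set $X\cap V$ has at least $D/\kappa_2>\kappa_1$ geometric points. By Lemma \ref{lem-count}(1), different varieties $V$ therefore give different finite sets $X\cap V$. Together these sets contain infinitely many closed points of $X\cap Y$, all of degree at most $\alpha D$. \qed

\begin{remark}\label{rmk-open}
Some genericity is necessary, since a complete intersection containing a line over $L$ has $a(X)=1$. The residual cycle cannot be omitted either: if $X$ has a rational point, projection from a general linear space of dimension $c-1$ through it gives $\aden(X)\leq D-1$. Our arguments leave two questions open.
\begin{enumerate}
\item They do not give the optimal values of $\kappa$ and $d_0$.
\item They do not apply over number fields, because the trace is built from differential forms on the parameter space. There, the analogue of Theorem \ref{thm-main} would include open cases of the Bombieri--Lang conjecture.
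\end{enumerate}
\end{remark}

\end{document}
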